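\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{propA}{Proposition A}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\Sm{\Sigma}
\newcommand\ep{\varepsilon}
\newcommand\ld{\lambda}
\newcommand\pl{\partial}
\newcommand\dd{\,\mathrm d}
\newcommand\BR{\mathbb R}
\newcommand\CH{\mathcal H}
\newcommand\CL{\mathcal L}
\newcommand\CG{\mathcal G}
\newcommand\CM{\mathcal M}
\newcommand\CD{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
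\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Sharp conditions for dynamical stability]{Sharp conditions for the dynamical stability of minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a compact oriented minimal submanifold $\Sm$ of any codimension is exponentially stable under the mean curvature flow, at every multiplicity. For integral Brakke flows with a mass bound between $Q|\Sm|$ and $(Q+1)|\Sm|$, this happens if and only if the second variation on $Q$-valued normal sections has a positive lower bound. The best lower bound is exactly the best rate of convergence. For $Q=1$, this replaces the strong stability assumed by Tsai--Wang and Lotay--Schulze with strict stability. We also give a necessary and sufficient condition for Brakke flows of general varifolds, with no bound on the mass.
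\end{abstract}

\maketitle

\section{Introduction}

In \cite{TW}, Tsai and Wang study the uniqueness and dynamical stability of a compact minimal submanifold $\Sm^n\subset(M,g)$. Its Jacobi operator is $(\nabla^\perp)^*\nabla^\perp+B$, where $B=\mathcal R-\mathcal A$ is a symmetric endomorphism of the normal bundle $N\Sm$ \cite{Simons}. They call $\Sm$ \emph{strongly stable} if $B$ is positive definite at every point. Under this assumption they prove that the mean curvature flow of any submanifold $C^1$ close to $\Sm$ converges to $\Sm$, and that a tubular neighborhood contains no other compact minimal submanifold of dimension at least $n$. Under the same assumption, Lotay and Schulze \cite{LS} extend the uniqueness to stationary integral varifolds. They also extend the convergence to enhanced Brakke flows that start from a cycle of mass less than $2|\Sm|$, homologous to $\Sm$ in a thin tube.

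Both papers rest on the convexity of the squared distance to $\Sm$ along $n$-planes, which is lost as soon as $B$ has a negative eigenvalue somewhere. If $\Sm$ is only \emph{strictly stable}, meaning that its Jacobi operator is positive, the theory of Simon \cite{Simon} and Naito \cite{Naito} applies to single-valued graphs which are small in a norm at least as strong as $C^2$. See also \cite{LT} for Hamiltonian perturbations of minimal Lagrangians.

In this paper we find the conditions that are necessary and sufficient. Throughout, $M$ is closed, and $\Sm$ is closed, connected and embedded, with volume $|\Sm|$.\footnote{For flows that start in a thin tube the closedness of $M$ is only a convenience. These flows will be shown to stay in a tube, and a thin tube can always be placed isometrically in a closed manifold.} Let $d$ be the distance to $\Sm$. The \emph{height} of a measure $\mu$ is $\hgt(\mu)=\sup_{\spt\mu}d$, with $\hgt(0)=0$. We say that $\Sm$ \emph{attracts a class of flows at rate $\ld>0$} if there are $\ep,C>0$ such that
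\[
\hgt(\mu_t)\le Ce^{-\ld t}\hgt(\mu_0)\qquad\text{for all }t\ge0
\]
for every flow in the class with $\hgt(\mu_0)\le\ep$.

For an integer $Q\ge1$, let
\begin{equation}\label{lamQ}
\ld_Q=\inf_u\frac{\int_\Sm\sum_{a=1}^Q\big(|\nabla^\perp u_a|^2+\ip{Bu_a}{u_a}\big)}{\int_\Sm\sum_{a=1}^Q|u_a|^2},
\end{equation}
where $u=\{u_1,\dots,u_Q\}$ runs over the nonzero Lipschitz $Q$-valued sections of $N\Sm$, in the sense of Almgren. Then $\ld_1\ge\ld_2\ge\cdots$, and $\ld_1$ is the first eigenvalue of the Jacobi operator. The numerator of \eqref{lamQ} was studied by Stuvard \cite{Stuvard}.

The first theorem says that these numbers govern the flow.

\begin{thmA}
Let $Q|\Sm|<\Lambda<(Q+1)|\Sm|$, and let $\mathcal F_\Lambda$ be the class of $n$-dimensional integral Brakke flows with $\mu_0(M)\le\Lambda$.
\begin{enumerate}
\item Suppose that $\ld_Q>0$. There are $\ep,C>0$ such that every flow in $\mathcal F_\Lambda$ with $\int d^2\dd\mu_0\le\ep^2$ satisfies
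\begin{equation}\label{decay}
\hgt(\mu_t)\le Ce^{-\ld_Qt}\Big(\int d^2\dd\mu_0\Big)^{1/2}\qquad\text{for all }t\ge1,
\end{equation}
and $\mu_t\to k\vol_\Sm$ as $t\to\infty$ for some $k\in\{0,\dots,Q\}$. Moreover, $\Sm$ attracts $\mathcal F_\Lambda$ at rate $\ld_Q$.
\item If $\Sm$ is orientable and attracts $\mathcal F_\Lambda$ at a rate $\ld>0$, then $\ld\le\ld_Q$.
\end{enumerate}
\end{thmA}

The initial measure in (i) need not be supported near $\Sm$. The second theorem concerns smooth convergence. The terminology for enhanced flows is recalled in \S\ref{sec_brakke}.

\begin{thmB}
Suppose that $\Sm$ is strictly stable.
\begin{enumerate}
\item The mean curvature flow of the graph of a smooth normal section with small $C^1$ norm exists for all time and converges smoothly to $\Sm$.
\item Let $\Lambda<2|\Sm|$. A flow in $\mathcal F_\Lambda$ with $\int d^2\dd\mu_0$ sufficiently small either vanishes in finite time or converges smoothly to $\Sm$. If $\Sm$ is oriented, the second alternative holds for every enhanced flow in $\mathcal F_\Lambda$ that starts from a cycle of degree one in a sufficiently thin tube.
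\item Suppose that $\Sm$ is oriented and $\ld_2>0$, and let $\Lambda<3|\Sm|$. Every compatible enhanced flow in $\mathcal F_\Lambda$ that starts from a cycle of degree one in a sufficiently thin tube converges smoothly to $\Sm$.
\end{enumerate}
In each case the convergence has multiplicity one, and is $O(e^{-\ld_1t})$ in every $C^j$ norm.
\end{thmB}

Part (i) is \cite[Theorem B]{TW} with strict stability in place of strong stability. That $C^1$ stability can be approached through White's regularity theorem is an observation of Schulze, recorded in a footnote of \cite{TW0}.

The third theorem has no mass bound. It involves a number $\ld_*$, defined in \S\ref{sec_star}, which again depends only on the metric of $\Sm$, the normal connection and $B$. It is the exponential decay rate of the expected length of a normal vector that is transported along Brownian motion on $\Sm$ and damped by $B$.

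\begin{thmC}
Consider the class of all $n$-dimensional Brakke flows, integral or not, of any mass. Then $\Sm$ attracts this class at every positive rate less than $\ld_*$, and at no positive rate greater than $\ld_*$. In particular, it attracts this class at some rate if and only if $\ld_*>0$.
\end{thmC}

The corresponding uniqueness statements are in Corollary \ref{cor_unique}. The hypotheses can be checked in the following cases.

\begin{propA}
\begin{enumerate}
\item Let $b(x)$ be the least eigenvalue of $B(x)$. Then $\ld_*$ and all the $\ld_Q$ are at least the first eigenvalue of the scalar operator $-\Delta+b$. In particular, they are positive if $\Sm$ is strongly stable. For a two-sided hypersurface they all equal $\ld_1$.
\item Let $\Sm$ be a complex submanifold of a K\"ahler manifold. If its normal bundle has \emph{some} Hermitian metric with negative definite mean curvature, then $\inf_Q\ld_Q>0$. This applies to every smooth curve of negative self-intersection in a K\"ahler surface.
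\end{enumerate}
\end{propA}

In (ii), strong stability would require the \emph{induced} metric to have negative mean curvature.

The examples in Appendix \ref{apx} show that the conditions are all different. For every $Q$ one can have $\ld_Q>0>\ld_{Q+1}$. One can have $\ld_1>0>\ld_2$ on a sphere, so it is not enough to test covering spaces. Finally, $\inf_Q\ld_Q>0$ does not give constants independent of the mass, even for smooth flows.

One question is left open. The necessity in Theorem C is proved with non-rectifiable varifolds, and we do not know in general whether $\ld_*>0$ is necessary for attracting the \emph{integral} flows of unbounded mass.

The main step for Theorem A is a Poincar\'e inequality for integral varifolds near $\Sm$, with the sharp constant $\ld_Q$ and an error of higher order (Proposition \ref{prop_poincare}). It takes the place of the pointwise convexity in \cite[Proposition 4.1]{TW}. For Theorem C, round tubes are replaced by the tubes of a Finsler norm.

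\section{Local geometry and Brakke flows near a minimal submanifold}

\subsection{Notations}\label{sec_notation}

Identify a thin tube $U$ around $\Sm$ with a disc bundle in $N\Sm$ by the exponential map. Let $\pi:U\to\Sm$ be the projection. Points are written $(x,y)$ with $y\in N_x\Sm$, so that $d=|y|$. Fix a smooth function $\psi$ on $M$ which equals $|y|^2$ on $U$ and is positive off $\Sm$. It is comparable to $d^2$ on $M$.

To compute at a point over $p\in\Sm$, take normal coordinates $x^i$ on $\Sm$ at $p$, and fibre coordinates $y^\alpha$ given by an orthonormal frame of $N\Sm$ that is parallel along the geodesics from $p$. Subscripts $i,\alpha$ on functions denote partial derivatives. At $(0,y)$ the vectors $\pl_i$ span the horizontal space $\CH$ of the normal connection. Choose $g$-orthonormal bases $e_i=\pl_i+O(|y|)$ of $\CH$ and $e_\alpha=\pl_\alpha+O(|y|)$ of $\CH^\perp$.

For an $n$-plane $L$ at this point, let $\Pi$ be the orthogonal projection onto $L$, and write $\nabla^L=\Pi\nabla$. Put
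\[
P_i^\alpha=\Pi_{i\alpha},\qquad \tau^2=\sum_\alpha\Pi_{\alpha\alpha}=\sum_i(1-\Pi_{ii}).
\]
We call $\tau$ the \emph{tilt} of $L$. Since $\Pi$ is an orthogonal projection,
\begin{equation}\label{proj}
|P|\le\tau,\qquad \Pi_{ij}=\delta_{ij}+O(\tau^2),\qquad \Pi_{\alpha\beta}=\sum_iP_i^\alpha P_i^\beta+O(\tau^4).
\end{equation}
The Jacobian $J$ of $\mathrm d\pi|_L$ satisfies $J^2=\det(\Pi_{ij})+O(|y|)$. Hence
\begin{equation}\label{jac}
J\le1+C|y|,\qquad |J-1|\le C(\tau^2+|y|).
\end{equation}

\subsection{The Hessian of a homogeneous function}

The following lemma extends the computation in \cite[\S4]{TW}.

\begin{lem}\label{lem_hess}
Let $\phi$ be smooth on $N\Sm$ away from the zero section, and positively homogeneous of degree two in $y$. With repeated indices summed,
\begin{equation}\label{hess}
\tr_L\Hess\phi=\phi_{ii}+\ip{D_y\phi}{By}+2\phi_{i\alpha}P_i^\alpha+\phi_{\alpha\beta}\Pi_{\alpha\beta}+O(|y|^3+|y|\tau^2).
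\end{equation}
\end{lem}

\begin{proof}
The slice $\{y=\text{const}\}$ is the graph of a local section whose normal Laplacian vanishes at $p$. The linearization of the mean curvature is minus the Jacobi operator, so the slice has mean curvature $-By+O(|y|^2)$ at $(0,y)$. Its tangent plane there is $\CH$, and $y^\alpha$ is constant on it. Therefore
\[
\tr_\CH\Hess y^\alpha=(By)^\alpha+O(|y|^2).
\]
Also, $\Hess x^k(e_i,e_j)$ and $\Hess y^\alpha(e_i,e_\beta)$ vanish at $y=0$, and so are $O(|y|)$. By homogeneity, $\phi_i,\phi_{ij}=O(|y|^2)$, $\phi_\alpha,\phi_{i\alpha}=O(|y|)$ and $\phi_{\alpha\beta}=O(1)$. Since $\mathrm dy^\alpha(e_i)=0$, the chain rule gives
\begin{align*}
\Hess\phi(e_i,e_j)&=\phi_{ij}+\phi_\alpha\Hess y^\alpha(e_i,e_j)+O(|y|^3),\\
\Hess\phi(e_i,e_\alpha)&=\phi_{i\alpha}+O(|y|^2),\qquad
\Hess\phi(e_\alpha,e_\beta)=\phi_{\alpha\beta}+O(|y|).
\end{align*}
Contract with $\Pi$ and use \eqref{proj}.
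\end{proof}

In particular,
\begin{equation}\label{hesspsi}
\tr_L\Hess\psi=2\tau^2+2\ip{By}{y}+O(|y|^3+|y|\tau^2).
\end{equation}
After shrinking $U$, it follows that
\begin{equation}\label{rough}
\tr_L\Hess\psi\ge\tau^2-C\psi\quad\text{on }U,\qquad \tr_L\Hess\psi\ge-C\psi\quad\text{on }M.
\end{equation}

\subsection{Brakke flows}\label{sec_brakke}

A \emph{Brakke flow} \cite{Brakke,Ilmanen} is a family $(\mu_t)_{t\ge0}$ of finite Radon measures on $M$ with the following properties. For almost every $t$, $\mu_t$ is the weight of an $n$-varifold $V_t$ whose first variation is $X\mapsto-\int\ip HX\dd\mu_t$, with $H\in L^2(\mu_t)$. For all $t_1<t_2$ and all $C^1$ functions $\zeta\ge0$ on $M\times[t_1,t_2]$,
\begin{equation}\label{brakke}
\int\zeta\dd\mu_t\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\pl_t\zeta+\ip{\nabla\zeta}H-\zeta|H|^2\big)\dd\mu_t\dd t.
\end{equation}
Thus the mass is non-increasing, and its drop bounds $\iint|H|^2$. If $\zeta$ is $C^2$, then
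\begin{equation}\label{brakke2}
\int\zeta\dd\mu_t\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\pl_t\zeta-\tr_L\Hess\zeta\big)\dd V_t\dd t.
\end{equation}
A flow on a bounded time interval is extended by zero. The flow is \emph{integral} if $V_t$ is integral for almost every $t$. The mean curvature of an integral varifold is almost everywhere perpendicular to it \cite[5.8]{Brakke}.

For every integral $n$-cycle $T_0$, Ilmanen \cite[8.1]{Ilmanen} constructs an \emph{enhanced flow}. It consists of an integral Brakke flow with $\mu_0=\|T_0\|$ and a locally integral current in $M\times[0,\infty)$ with boundary $T_0$. The mass of this current is absolutely continuous in time, and its time slices satisfy $\|T_t\|\le\mu_t$. Suppose that $\Sm$ is oriented. A cycle $T$ in $U$ has \emph{degree} $j$ if $\pi_\#T=j[\![\Sm]\!]$, that is, if it is homologous to $j\Sm$ in $U$. As long as an enhanced flow stays in a compact subset of $U$, the degree $j$ of $T_t$ is constant; see \cite[\S2]{LS}. By \eqref{jac},
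\begin{equation}\label{degree}
\mu_t(M)\ge\big(1-C\hgt(\mu_t)\big)\,|j|\,|\Sm|.
\end{equation}
The enhanced flow is \emph{compatible} if, for almost every $t$, the multiplicities of $V_t$ and $T_t$ agree modulo two almost everywhere. White \cite[\S4]{White09}, working in Euclidean space, shows that Ilmanen's construction has this property. We use it only as a hypothesis in Theorem B(iii).

We need two standard facts in a particular form. The first is a variant of White's barrier principle; compare \cite[Appendix A]{LS}.

\begin{lem}\label{lem_barrier}
Let $\phi\ge0$ be continuous on $M$ and smooth where it is positive. Let $\ld\in\BR$ and $0<a_0\le\infty$. Suppose that
\[
\tr_L\Hess\phi\ge2\ld\phi-C|\nabla^L\phi|\qquad\text{for all $L$, wherever }0<\phi<a_0.
\]
Let $a>0$ satisfy $ae^{-2\ld t}<a_0$ on $[0,T]$. If a Brakke flow has $\phi\le a$ on $\spt\mu_0$, then $\phi\le ae^{-2\ld t}$ on $\spt\mu_t$ for $t\le T$.
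\end{lem}

\begin{proof}
Put $w=e^{2\ld t}\phi-a$ and $\zeta=w_+^3$. Where $\phi<a_0$,
\[
\pl_t\zeta-\tr_L\Hess\zeta\le3Cw_+^2|\nabla^Lw|-6w_+|\nabla^Lw|^2\le C'\zeta.
\]
Where $\phi\ge a_0$, the function $\zeta$ has a positive lower bound, so the left side is again at most $C'\zeta$ for large $C'$. Now \eqref{brakke2}, applied to $e^{-C't}\zeta$, gives $\int\zeta\dd\mu_t=0$.
\end{proof}

By \eqref{rough}, \eqref{brakke2} and this lemma, every Brakke flow satisfies
\begin{equation}\label{short}
\hgt(\mu_t)\le C\hgt(\mu_0),\qquad\int\psi\dd\mu_t\le C\int\psi\dd\mu_0\qquad\text{for }0\le t\le1.
\end{equation}

\begin{lem}\label{lem_mean}
Let $f=\psi$ or $f=1$. For an integral Brakke flow and $1\le t-s\le2$, we have $f\le C\int f\dd\mu_s$ on $\spt\mu_t$.
\end{lem}

\begin{proof}
Embed $M$ isometrically in a Euclidean space, and let
\[
\rho(z,t)=(4\pi(t_0-t))^{-n/2}\exp\big(-|z-z_0|^2/4(t_0-t)\big).
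\]
Huisken's identity \cite{Huisken} reads $\pl_t\rho+\tr_LD^2\rho+|(D\rho)^\perp|^2/\rho=0$, where $\perp$ denotes the component normal to $L$. For $L\subset TM$ we have $\tr_L\Hess\rho=\tr_LD^2\rho+\ip{D\rho}{A_L}$, where $A_L$ is bounded and normal to $M$. The vector $H$ is tangent to $M$ and normal to $L$. Completing squares,
\[
\pl_t\rho+\tr_L\Hess\rho+2\ip{\nabla\rho}H-\rho|H|^2\le C\rho.
\]
Put $\zeta=f\rho$ in \eqref{brakke}, and add the first variation identity for the field $f\nabla\rho-\rho\nabla f$. The integrand becomes $f$ times the left side above, minus $\rho\tr_L\Hess f$. By \eqref{rough} this is at most $Cf\rho$. Including a factor $e^{-Ct}$ in $\zeta$, we find that
\begin{equation}\label{mono}
e^{-Ct}\int f\rho\dd\mu_t\quad\text{is non-increasing for }t<t_0.
\end{equation}
Suppose that $V_t$ is integral and $\frac12\le t-s\le2$. At $\mu_t$-almost every $z_0$ there is a tangent plane of multiplicity at least one. Letting $t_0\downarrow t$ in \eqref{mono} gives $f(z_0)\le C\int f\dd\mu_s$. This proves the lemma for almost every $t$. The other times follow, since $\mu_t(\zeta)\le\liminf_{t'\uparrow t}\mu_{t'}(\zeta)$ for smooth $\zeta\ge0$ by \eqref{brakke2}.
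\end{proof}

\section{Multivalued sections and stability conditions}

\subsection{The numbers $\ld_Q$}\label{sec_Q}

Fix an isometric embedding of $N\Sm$ into a trivial bundle $\Sm\times\BR^l$. Let $\mathcal A_Q(\BR^l)$ be the space of sums of $Q$ Dirac masses, with the metric
\[
\CG\Big(\sum\delta_{y_a},\sum\delta_{y'_a}\Big)^2=\min_{\varsigma\in S_Q}\sum_a|y_a-y'_{\varsigma(a)}|^2.
\]
A \emph{Lipschitz $Q$-valued section} is a Lipschitz map $u=\sum\delta_{u_a}:\Sm\to\mathcal A_Q(\BR^l)$ with $u_a(x)\in N_x\Sm$. Adding a zero sheet shows that $\ld_{Q+1}\le\ld_Q$. We use the following facts, due to Almgren \cite{Almgren}.
\begin{itemize}
\item A Lipschitz map from a subset of $\Sm$ to $\mathcal A_Q(\BR^l)$ extends to $\Sm$, with the Lipschitz constant multiplied by at most $C(\Sm,Q,l)$ \cite[Theorem 1.7]{DS11}.
\item There is a countable measurable partition of $\Sm$ such that the $u_a$ can be chosen Lipschitz on each piece \cite[Lemma 1.1]{DS15}. This defines $\nabla^\perp u_a$ almost everywhere.
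\item If $\Sm$ is oriented, the graph of $u$ is an integral cycle of degree $Q$. Its mass, and the integrals of forms over it, are computed sheet by sheet \cite[\S1 and Theorem 2.1]{DS15}.
\end{itemize}
The expansion of the area element of a normal graph is pointwise \cite[\S6.2.1]{TW}. So if $E(u)$ denotes the numerator in \eqref{lamQ}, the graph of $\ep u$ has mass
\begin{equation}\label{area}
Q|\Sm|+\tfrac12\ep^2E(u)+O(\ep^3).
\end{equation}

\subsection{The number $\ld_*$}\label{sec_star}

A \emph{Finsler norm} on $N\Sm$ is a fibrewise norm $h(x,v)$, smooth for $v\ne0$, such that $D_v^2(h^2)$ is positive definite. In the coordinates of \S\ref{sec_notation}, define
\[
\CL h=-\sum_ih_{ii}+\ip{D_vh}{Bv}.
\]
The first sum is the horizontal Laplacian.

Let $X_t$ be the Brownian motion on $\Sm$ with generator $\Delta$, starting at $x$. Let $v_t\in N_{X_t}\Sm$ solve the covariant equation $\frac{D}{\mathrm dt}v_t=-Bv_t$ along $X_t$, with $v_0=v$. The diffusion $(X_t,v_t)$ has generator $-\CL$. The vector $v_t$ is linear in $v$, and $e^{-Ct}|v|\le|v_t|\le e^{Ct}|v|$. Put
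\[
h^t(x,v)=\mathbb E\,|v_t|.
\]
By the theory of stochastic flows with smooth coefficients \cite[Chapter V]{IW}, $h^t$ is smooth for $t\ge0$ and $v\ne0$, and
\begin{equation}\label{kolm}
\pl_th^t=-\CL h^t,\qquad h^0=|v|.
\end{equation}
For each path, the Hessian of $v\mapsto|v_t|$ is non-negative with kernel $\BR v$. The expectation has the same property, so $h^t$ is a Finsler norm. By the Markov property, $\max_{|v|=1}h^t$ is submultiplicative in $t$. We may therefore define
\begin{equation}\label{lamstar}
\ld_*=-\lim_{t\to\infty}\frac1t\log\max_{|v|=1}h^t.
\end{equation}
Damped transport is a familiar tool for Bochner-type theorems; see \cite{ER}. Its use here is suggested by the stochastic representation of the level set flow due to Soner and Touzi \cite{ST}.

\begin{lem}\label{lem_norm}
For every $\ld<\ld_*$ there is a Finsler norm with $\CL h\ge\ld h$.
\end{lem}

\begin{proof}
Choose $T>0$ with $e^{\ld T}h^T\le h^0$, and let $h=\int_0^Te^{\ld t}h^t\dd t$. By \eqref{kolm}, $\CL h=h^0-e^{\ld T}h^T+\ld h$.
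\end{proof}

\subsection{Proof of Proposition A}

(i) The function $|u|=(\sum|u_a|^2)^{1/2}$ is Lipschitz, and $|\nabla|u||^2\le\sum|\nabla^\perp u_a|^2$. This gives the bound for $\ld_Q$. Next, $|v_t|\le|v|\exp(-\int_0^tb(X_s)\dd s)$. By the Feynman--Kac formula, $h^t\le|v|\,e^{t(\Delta-b)}1$, with equality in codimension one. Comparing $1$ with the positive first eigenfunction of $-\Delta+b$ gives the bound for $\ld_*$, and the assertion on hypersurfaces.

(ii) Let $\omega$ be the K\"ahler form of $\Sm$, and let $p=n/2$. Take any Hermitian metric on the holomorphic bundle $N\Sm$. Write $\nabla'+\bar\pl$ for its Chern connection and $K$ for its mean curvature, the contraction of $\sqrt{-1}$ times the curvature with $\omega$. Integrating the exact form $\sqrt{-1}\,\pl\bar\pl|y|^2\wedge\pi^*\omega^{p-1}$ over the graph of $u$, which is a cycle, gives the Bochner--Kodaira identity
\begin{equation}\label{BK}
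\int_\Sm\sum_a\big(|\nabla'u_a|^2-|\bar\pl u_a|^2-\ip{Ku_a}{u_a}\big)=0.
\end{equation}
For the induced metric, $B=-K$ by \cite[\S3.5]{Simons}. Hence $E(u)=2\int\sum|\bar\pl u_a|^2$. For a metric with $K\le-c<0$, \eqref{BK} gives $\int\sum|\bar\pl u_a|^2\ge c\int\sum|u_a|^2$. The two metrics are uniformly equivalent and $\bar\pl$ does not depend on them, so $\inf_Q\ld_Q>0$. Finally, a line bundle of negative degree over a curve has a metric of negative curvature. \qed

\section{The convexity of Finsler tubes and flows of arbitrary mass}

\subsection{The Hessian of the dual norm}

Let $h$ be a Finsler norm, and let $\phi(x,\cdot)$ be the Legendre transform of $\frac12h(x,\cdot)^2$. It is homogeneous of degree two. We evaluate $\phi$ at $y\neq0$ and $h$ at the corresponding point $v=D_y\phi$. Thus $y=hD_vh$ and $\phi=\frac12h^2$.

\begin{lem}\label{lem_finsler}
If $|y|$ is small, then for every $n$-plane $L$,
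\begin{equation}\label{fins1}
\tr_L\Hess\phi\ge h\CL h-C|\nabla^L\phi|-C|y|^3.
\end{equation}
Moreover, there is a field of linear maps $P^*:T_x\Sm\to N_x\Sm$, smooth for $y\ne0$ and homogeneous of degree one, whose graph $L^*=\operatorname{span}\{\pl_i+P_i^{*\alpha}\pl_\alpha\}$ satisfies
\begin{equation}\label{fins2}
\nabla^{L^*}\phi=0,\qquad\tr_{L^*}\Hess\phi=h\CL h+O(|y|^3).
\end{equation}
\end{lem}

\begin{proof}
Let $G=D_y^2\phi$. It is uniformly positive definite, $Gy=v$, and $\ip{Gy}y=h^2$. If $\tau\ge K|y|$ with $K$ large, the term $\phi_{\alpha\beta}\Pi_{\alpha\beta}\ge c\tau^2$ dominates $h\CL h$ and all other terms of \eqref{hess}. In this case \eqref{fins1} holds.

Suppose that $\tau\le K|y|$. For each $i$ and $\xi\in N_x\Sm$ put, without summation,
\[
q_i(\xi)=\phi_{ii}+2\ip{D_y\phi_i}\xi+\ip{G\xi}\xi,\qquad l_i(\xi)=\phi_i+\ip v\xi.
\]
By \eqref{proj} and \eqref{hess},
\begin{equation}\label{fins3}
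\tr_L\Hess\phi=\sum_iq_i(P_i)+h\ip{D_vh}{Bv}+O(|y|^3),\qquad \mathrm d\phi(\Pi e_i)=l_i(P_i)+O(|y|^3).
\end{equation}
The Legendre transform satisfies $\phi_i=-hh_i$. At fixed $v$, the derivative of $y$ in $x^i$ is $\xi_i=-G^{-1}D_y\phi_i$. Differentiating $\phi_i=-hh_i$ at fixed $v$ gives $q_i(\xi_i)=-hh_{ii}-h_i^2$. Hence
\[
q_i(\xi)=-hh_{ii}-h_i^2+\ip{G(\xi-\xi_i)}{\xi-\xi_i}.
\]
By homogeneity $\ip v{\xi_i}=-2\phi_i$, so $\ip{Gy}{\xi-\xi_i}=l_i(\xi)-hh_i$. The Cauchy--Schwarz inequality for $G$ now gives
\[
q_i(\xi)\ge-hh_{ii}-h_i^2+\big(l_i(\xi)/h-h_i\big)^2\ge-hh_{ii}-C|l_i(\xi)|.
\]
With \eqref{fins3}, this proves \eqref{fins1}.

For $P_i^*=\xi_i-(h_i/h)y$ we have $l_i(P_i^*)=0$ and $q_i(P_i^*)=-hh_{ii}$. The first equality says that $\mathrm d\phi$ vanishes on $L^*$. The plane $L^*$ has $\tau=O(|y|)$ and $P_i=P_i^*+O(|y|^2)$, so \eqref{fins2} follows from \eqref{fins3}.
\end{proof}

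\subsection{Proof of Theorem C}

Let $0<\ld<\ld'<\ld_*$, and take $h$ with $\CL h\ge\ld'h$ from Lemma \ref{lem_norm}. By \eqref{fins1}, $\tr_L\Hess\phi\ge2\ld\phi-C|\nabla^L\phi|$ near $\Sm$. Extend $\phi$ to $M$ so that it is smooth and positive off $\Sm$. It is comparable to $d^2$, so Lemma \ref{lem_barrier} shows that $\Sm$ attracts all Brakke flows at rate $\ld$.

Conversely, suppose that $\Sm$ attracts all Brakke flows at rate $\ld$, with constant $C_1$. Fix $T,\eta>0$. For $0\le t\le T$, let $\phi^t$ and $P^*$ be associated with the norm $h=e^{-\eta t}h^t$. By \eqref{kolm},
\[
\pl_t\phi^t=-h\,\pl_th=h\CL h+\eta h^2.
\]
The error in \eqref{fins2} is uniform for $t\in[0,T]$. So, for all small $a>0$,
\begin{equation}\label{sub}
\pl_t\phi^t\ge\tr_{L^*}\Hess\phi^t\qquad\text{where }0<\phi^t\le2a.
\end{equation}

Let $L_t$ be the graph of $\chi(\phi^t)P^*$, where the smooth function $\chi$ is $0$ on $[0,a/4]$ and $1$ on $[a/2,\infty)$. This is a smooth plane field on $\{\phi^t\le2a\}$; denote its projection by $\Pi$. Let $F$ be smooth and non-increasing, equal to $1$ on $[0,a/2]$, and positive exactly on $[0,a)$. Define a varifold $V_t$ by placing the plane $L_t$ at each point, with weight
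\[
\mu_t=f\vol_M,\qquad f=e^{-Kt}F(\phi^t).
\]
We have $\Pi\nabla f=0$ everywhere. Integration by parts shows that $V_t$ has mean curvature $H=\Div\Pi$, which is smooth and independent of $K$. Where $\phi^t>a/2$, the identity $\Div(\Pi\nabla\phi^t)=0$ gives $\ip H{\nabla\phi^t}=-\tr_{L^*}\Hess\phi^t$. Therefore
\[
\pl_tf+\Div(fH)+f|H|^2=f\big(-K+\Div H+|H|^2\big)+e^{-Kt}F'(\phi^t)\big(\pl_t\phi^t-\tr_{L^*}\Hess\phi^t\big).
\]
By \eqref{sub}, this is non-positive when $K$ is large. Multiplying by $\zeta\ge0$ and integrating gives \eqref{brakke}. Thus $\mu_t$ is a Brakke flow on $[0,T]$.

Its support is $\{\phi^t\le a\}$. In each fibre this is the convex body with support function $\sqrt{2a}\,e^{-\eta t}h^t$. Hence $\hgt(\mu_t)=\sqrt{2a}\,e^{-\eta t}\max_{|v|=1}h^t$. For small $a$ the hypothesis gives
\[
e^{-\eta T}\max_{|v|=1}h^T\le C_1e^{-\ld T}.
\]
Let $\eta\to0$ and then $T\to\infty$. By \eqref{lamstar}, $\ld\le\ld_*$. \qed

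\section{Estimates for integral varifolds in a thin tube}

In this section $\Lambda<(Q+1)|\Sm|$ is fixed, and $\ld_Q$ may have either sign. Constants depend on $M,\Sm,Q$ and $\Lambda$.

\begin{prop}\label{prop_poincare}
There are $\alpha,\ep_0,C>0$ with the following property. Let $0<\ep\le\ep_0$. Let $V$ be an integral $n$-varifold with weight $\mu$, whose first variation is represented by $H\in L^2(\mu)$. If $\hgt(\mu)\le\ep$ and $\mu(M)\le\Lambda$, then
\begin{equation}\label{poincare}
\int\tr_L\Hess\psi\dd V\ge2\ld_Q\int\psi\dd\mu-C\ep^{2+\alpha}\Big(1+\int|H|^2\dd\mu\Big).
\end{equation}
\end{prop}

By \eqref{rough}, $\tr_L\Hess\psi-2\ld_Q\psi\ge\tau^2-C\ep^2$ on the support. So \eqref{poincare} holds for any $\alpha\le1$ if $\int\tau^2\dd\mu>C_0\ep^2$, with $C_0$ a large fixed constant, or if $\int|H|^2\dd\mu>\ep^{-1}$. For the rest of the section we assume that $\ep$ is small and
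\begin{equation}\label{standing}
\hgt(\mu)\le\ep,\qquad\mu(M)\le\Lambda,\qquad\int\tau^2\dd\mu\le C_0\ep^2,\qquad\int|H|^2\dd\mu\le\ep^{-1}.
\end{equation}

We will compare $V$ with multivalued graphs. Such approximations go back to Almgren \cite{Almgren} and Brakke \cite{Brakke}; see also Menne \cite{Menne}. Here the mean curvature is not small, and the Lipschitz constant must be allowed to be of order $\ep$. We therefore give a direct construction from the slices of $V$ by the fibres of $\pi$, in the spirit of the one for currents in \cite{DS14}.

\subsection{A weak type inequality}

The next lemma is a quantitative form of Allard's strong constancy lemma \cite{Allard}; for the method see also \cite{DDG}. Fix $\varrho\in C_c^\infty(B_{5/4})$ in $\BR^n$, non-negative, of integral one, and positive on $\overline B_1$.

\begin{lem}\label{lem_weak}
Let $f\in L^1(B_2)$ satisfy $|\int f\Div\xi|\le a\|\xi\|_{C^1}$ for all $\xi\in C_c^\infty(B_2;\BR^n)$. Then, for all $s>0$,
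\[
\Big|\Big\{x\in B_1:\big|f(x)-\textstyle\int\varrho f\big|>s\Big\}\Big|\le Ca/s.
\]
\end{lem}

\begin{proof}
By the Hahn--Banach theorem, $Df=\Div X+Y$, where $X$ and $Y$ are measures of total variation at most $Ca$. After mollifying, we may assume that $f,X,Y$ are smooth on $B_{7/4}$. Let $\chi\in C_c^\infty(B_{7/4})$ equal one on $B_{3/2}$, and let $w$ be the Newtonian potential with $\Delta w=\Div(\Div(\chi X)+\chi Y)$. The Calder\'on--Zygmund weak $(1,1)$ inequality gives $|B_2\cap\{|w|>s\}|\le Ca/s$. Also, $|\int w\zeta|\le Ca\|\zeta\|_{C^2}$ for $\zeta\in C_c^\infty(B_2)$.

The function $f-w$ is harmonic on $B_{3/2}$. Pairing its gradient with radial bump functions and using the mean value property, we get $|D(f-w)|\le Ca$ on $B_{5/4}$. Since $|\int\varrho w|\le Ca$, it follows that $|f-\int\varrho f|\le|w|+Ca$ on $B_1$. This proves the lemma for $s>2Ca$, and for smaller $s$ it is trivial.
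\end{proof}

\subsection{The slices of the varifold}

Let $V$ be carried by the rectifiable set $R$, with multiplicity $\theta$. For almost every $x\in\Sm$, the slice
\[
\nu_x=\sum_{(x,y)\in R}\theta(x,y)\,\delta_y
\]
is a finite sum of Dirac masses in $N_x\Sm\subset\BR^l$. The area formula says that $\int_\Sm\nu_x(\Phi(x,\cdot))\dd x=\int\Phi J\dd\mu$. Define two measures on $\Sm$ by
\[
\sigma=\pi_\#\big((\tau+\ep)\mu\big),\qquad\beta=\pi_\#\big(\tau|H|\mu\big).
\]
By \eqref{standing}, $\sigma(\Sm)\le C\ep$ and $\beta(\Sm)\le C\ep^{1/2}$. Fix $r_0\le1$ with $2r_0$ less than the injectivity radius of $\Sm$.

\begin{lem}\label{lem_slice}
Let $\varphi\in C^1(\BR^l)$ with $|\varphi|\le1$, let $x\in\Sm$, and let $r\le r_0$. Let $c$ be the $\varrho$-average of $x'\mapsto\nu_{x'}(\varphi)$ in normal coordinates at $x$, rescaled by $r$. Then, for all $s>0$,
\begin{equation}\label{slice}
\big|\{x'\in B_r(x):|\nu_{x'}(\varphi)-c|>s\}\big|\le\frac Cs\Big((1+r\Lip\varphi)\,\sigma(B_{2r}(x))+r\beta(B_{2r}(x))\Big).
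\end{equation}
\end{lem}

\begin{proof}
Let $\xi$ be a vector field on $\Sm$, and let $\tilde\xi$ be its lift to $\CH$. The quantities $\Div_L\tilde\xi$ and $J\,(\Div\xi)\circ\pi$ are linear in $(\xi,\nabla\xi)$. Their coefficients are Lipschitz in the point and the plane, and they agree when $y=0$ and $L=T_x\Sm$. Hence
\[
|\Div_L\tilde\xi-J\,(\Div\xi)\circ\pi|\le C(\tau+\ep)(|\xi|+|\nabla\xi|).
\]
The map $y:U\to\BR^l$ has derivative $O(\ep)$ along $\CH$, so $|\nabla^L(\varphi(y))|\le C(\tau+\ep)\Lip\varphi$. Since $H\perp L$ and $\tilde\xi\in\CH$, we have $|\ip H{\tilde\xi}|\le C\tau|H||\xi|$. The first variation identity for $\varphi(y)\tilde\xi$ therefore gives
\[
\Big|\int_\Sm\nu_{x'}(\varphi)\Div\xi\dd x'\Big|\le C\int\big(|\nabla\xi|+(1+\Lip\varphi)|\xi|\big)\dd\sigma+C\int|\xi|\dd\beta.
\]
In normal coordinates take $\xi=r\xi_0(\cdot/r)/\sqrt{\det g_\Sm}$, with $\xi_0\in C_c^\infty(B_2;\BR^n)$, and apply Lemma \ref{lem_weak}.
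\end{proof}

Let $f(x)=\nu_x(1)$, the number of points over $x$ counted with multiplicity.

\begin{lem}\label{lem_count}
There is $k\in\{0,\dots,Q\}$ such that $\int_\Sm|f-k|\le C\ep^{1/2}$.
\end{lem}

\begin{proof}
Cover $\Sm$ by finitely many balls of radius $r_0$, and apply \eqref{slice} on each with $\varphi=1$. The right side is at most $C\ep^{1/2}/s$. Since $f$ is integer valued, taking for $s$ a large multiple of $\ep^{1/2}$ shows that $|c-k|\le C\ep^{1/2}$ for an integer $k\ge0$. Taking $s=\frac12$ shows that $f=k$ on the ball outside a set of measure $C\ep^{1/2}$. As $\Sm$ is connected, $k$ is the same for all the balls. By \eqref{jac},
\[
k\big(|\Sm|-C\ep^{1/2}\big)\le\int f\le(1+C\ep)\Lambda,
\]
so $k\le Q$. Finally, in each chart, $\int\varrho|f-k|=(c-k)+2\int\varrho\,(k-f)_+\le C\ep^{1/2}$.
\end{proof}

\subsection{Lipschitz approximation}

Let $\CM$ denote the centered Hardy--Littlewood maximal operator on $\Sm$.

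\begin{lem}\label{lem_lip}
There is $\delta_0>0$ such that the following holds for $\ep\le\ell\le\delta_0$. Put
\[
K_\ell=\{\CM\sigma\le\ell\}\cap\{\CM\beta\le\delta_0\}.
\]
There is a Lipschitz $k$-valued section $u$, with $|u_a|\le\ep$ and $|\nabla^\perp u_a|\le C\ell$, such that $u(x)=\nu_x$ for almost every $x\in K_\ell$. For $k=0$ this means that $\nu_x=0$ for almost every $x\in K_\ell$.
\end{lem}

\begin{proof}
Let $x\in K_\ell$ and $r\le r_0$. If $|\varphi|\le1$ and $\Lip\varphi\le\delta_0/(\ell r)$, then \eqref{slice} gives
\begin{equation}\label{most}
|\nu_{x'}(\varphi)-c|\le\tfrac14\quad\text{for all but a fraction $\delta=C\delta_0$ of the points }x'\in B_r(x).
\end{equation}
Choose $\delta_0$ so small that the following holds. If one ball contains another, their radii are at most $r_0$ and have ratio at most two, and a fraction $10\delta$ is removed from each, then what remains of them still intersects.

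Taking $\varphi=1$ in \eqref{most}, we see that $f$ equals some integer on all but a fraction $\delta$ of $B_r(x)$. By the choice of $\delta_0$, this integer does not depend on $r$. By Lemma \ref{lem_count} it is $k$. This settles the case $k=0$.

Next we choose $\varphi$ at random. Tile $\BR^l$ by cubes of side $a$, and translate the tiling by a uniformly distributed vector. In each cube take a bump function with values in $[0,1]$, supported in the cube, and equal to one on the concentric cube with volume fraction $1-\frac1{4Q}$. Keep each bump independently with probability $\frac12$, and let $\varphi$ be the sum of those kept. Then $\Lip\varphi\le C_1/a$, and we take $a=C_1\ell r/\delta_0$.

Suppose that $T,T'\in\mathcal A_k(\BR^l)$ and $\CG(T,T')>\sqrt{kl}\,a$. With probability at least $\frac12$, all their points lie in the smaller concentric cubes. Some cube must then contain different numbers of points of $T$ and $T'$, for otherwise we could match the points within cubes. For at least one of the two choices at that cube, the integer $T(\varphi)-T'(\varphi)$ is nonzero. Thus $|T(\varphi)-T'(\varphi)|\ge1$ with probability at least $\frac14$.

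For each $\varphi$, \eqref{most} shows that $|\nu_{x'}(\varphi)-\nu_{x''}(\varphi)|\ge1$ for at most a fraction $2\delta$ of the pairs $(x',x'')\in B_r(x)^2$. Now average over $\varphi$. For all but a fraction $8\delta+2\delta$ of the pairs, both slices have $k$ points and $\CG(\nu_{x'},\nu_{x''})\le C\ell r$. By Fubini's theorem there is $T_{x,r}\in\mathcal A_k(\BR^l)$ such that
\[
f(x')=k\quad\text{and}\quad\CG(\nu_{x'},T_{x,r})\le C\ell r
\]
for all but a fraction $10\delta$ of the points $x'\in B_r(x)$.

By the choice of $\delta_0$, $\CG(T_{x,r},T_{x,r/2})\le C\ell r$. If $x$ is a point of approximate continuity of $x'\mapsto\nu_{x'}$, then $f(x)=k$ and $T_{x,r}\to\nu_x$ as $r\to0$. Summing a geometric series gives $\CG(\nu_x,T_{x,r})\le C\ell r$. Let $x,x'\in K_\ell$ be two such points, at distance $r\le r_0/2$. Since $B_r(x')\subset B_{2r}(x)$, we also have $\CG(T_{x,2r},T_{x',r})\le C\ell r$. Hence $\CG(\nu_x,\nu_{x'})\le C\ell r$. For $r>r_0/2$ the same bound holds, because $|y|\le\ep\le\ell$.

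Extend this $C\ell$-Lipschitz map to $\Sm$. Retract each of its $k$ values to the ball of radius $\ep$ in $\BR^l$, and then project it orthogonally to $N_x\Sm$. The result is the required section.
\end{proof}

\subsection{Proof of Proposition \ref{prop_poincare}}

Put $W=\ip{By}y-\ld_Q|y|^2$ and $\CD=\int(\tau^2+W)\dd\mu$. By \eqref{hesspsi} and \eqref{standing}, it suffices to show that $\CD\ge-C\ep^{2+\alpha}$.

\emph{Step 1: comparison at one level.} Let $u$ be given by Lemma \ref{lem_lip}, and put $Z_\ell=\Sm\setminus K_\ell$. Two rectifiable sets have the same tangent plane at almost every common point. So, over almost every $x\in K_\ell$, the tilt of $V$ at $u_a(x)$ satisfies $\tau^2=(1+O(\ell))|\nabla^\perp u_a|^2$. By the area formula and \eqref{jac},
\[
\int_\Sm\sum_a|\nabla^\perp u_a|^2\le\int_{\pi^{-1}K_\ell}\tau^2\dd\mu+C\ell\ep^2+C\ell^2|Z_\ell|.
\]
Since $|W|\le C\ep^2$, Lemma \ref{lem_count} gives
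\[
\Big|\int W\dd\mu-\int_\Sm\sum_aW(u_a)\Big|\le C\ep^2\Big(\int|1-J|\dd\mu+\int_{Z_\ell}(f+k)\Big)\le C\ep^2\big(\ep^{1/2}+|Z_\ell|\big).
\]
Because $k\le Q$, the definition of $\ld_Q$ gives $\int\sum_a(|\nabla^\perp u_a|^2+W(u_a))\ge0$. Therefore
\begin{equation}\label{level}
\CD\ge\int_{\pi^{-1}Z_\ell}\tau^2\dd\mu-C\ell^2|Z_\ell|-C\ep^2\big(\ell+\ep^{1/2}\big).
\end{equation}

\emph{Step 2: the size of $Z_\ell$.} Let $R'\subset R$ be the set where $J\ge\frac12$ and $f\circ\pi=k$. By \eqref{jac} and Lemma \ref{lem_count},
\[
\mu(R\setminus R')\le2\int|1-J|\dd\mu+2\int_{\{f\ne k\}}f\le C\ep^{1/2}.
\]
Define a function $G$ on $\Sm$ by
\[
\ep\,G(x)=\sum_{(x,y)\in R'}\theta\,(\tau+\ep)/J.
\]
Then $\sigma=\ep G\vol_\Sm+\sigma'$ with $\sigma'\ge0$, and $\sigma'(\Sm)\le C\ep^{5/4}$ by the Cauchy--Schwarz inequality. The sum defining $G$ has at most $Q$ terms, counted with multiplicity. So, for every Borel set $Z\subset\Sm$,
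\begin{equation}\label{G2}
\int_ZG^2\le C\ep^{-2}\int_{\pi^{-1}Z}\tau^2\dd\mu+C|Z|.
\end{equation}
In particular, $\int_\Sm G^2\le C$.

Take $\ell=s\ep$, with $1\le s\le S=\ep^{-1/8}$. Up to a null set, $\{G>s\}\subset Z_\ell$. In the other direction, $Z_\ell$ is covered by $\{\CM G>s/2\}$, $\{\CM\sigma'>s\ep/2\}$ and $\{\CM\beta>\delta_0\}$. The weak type maximal inequality gives
\[
|Z_\ell|\le\frac Cs\int_{\{G>s/4\}}G+\frac{C\ep^{1/4}}s+C\ep^{1/2}.
\]
Substituting these facts and \eqref{G2} into \eqref{level}, we obtain constants $c_2,C_2>0$ with
\begin{equation}\label{level2}
\ep^{-2}\CD+C_2\ep^{1/8}\ge c_2\int_{\{G>s\}}G^2-C_2\,s\int_{\{G>s/4\}}G\qquad\text{for }1\le s\le S.
\end{equation}

\emph{Step 3: averaging over the levels.} We use the device behind Gehring's lemma \cite{Gehring}; a variant of that lemma is applied to stationary multivalued graphs in \cite{HS}. Multiply \eqref{level2} by $\gamma s^{\gamma-1}$, where $0<\gamma\le1$, and integrate over $[1,S]$. By Fubini's theorem,
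\begin{align*}
(S^\gamma-1)\big(\ep^{-2}\CD+C_2\ep^{1/8}\big)
&\ge c_2\int G^2\big(\min(G,S)^\gamma-1\big)-C_2\gamma\int G\min(4G,S)^{1+\gamma}\\
&\ge(c_2-16C_2\gamma)\int G^2\min(G,S)^\gamma-c_2\int G^2.
\end{align*}
Fix $\gamma\le c_2/(16C_2)$. The right side is then at least $-C$. Hence $\CD\ge-C\ep^{2+\gamma/8}$, and the proposition holds with $\alpha=\gamma/8$. \qed

\section{Stability of integral Brakke flows}

Throughout this section, $I(t)=\int\psi\dd\mu_t$.

\subsection{Proof of Theorem A(i)}\label{sec_A1}

Write $\ld=\ld_Q>0$ and $a_j=e^{2\ld j}I(j)$. By Lemma \ref{lem_mean},
\begin{equation}\label{step}
\hgt(\mu_t)^2\le CI(j-1)\qquad\text{for }j\ge1,\ t\in[j,j+1].
\end{equation}
If $I(j-1)$ is small, Proposition \ref{prop_poincare} applies at almost every such $t$, with $\ep^2=CI(j-1)$. (If $I(j-1)=0$, the flow is supported in $\Sm$ from then on, and the next inequality is trivial.) Put $\zeta=e^{2\ld t}\psi$ in \eqref{brakke2}, and use $\iint|H|^2\le\Lambda$. This gives
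\[
a_{j+1}\le a_j+Ce^{2\ld j}I(j-1)^{1+\alpha/2}\le a_j+Ce^{-\alpha\ld j}a_{j-1}^{1+\alpha/2}.
\]
Let $A=\max(a_0,a_1)$, which is at most $CI(0)$ by \eqref{short}. If $I(0)$ is small, then
\[
C(2A)^{1+\alpha/2}\sum_{j\geq1}e^{-\alpha\ld j}\le A.
\]
By induction, $a_j\le2A$ for every $j$; this also keeps $I(j)$ small. Now \eqref{decay} follows from \eqref{step}. Together with \eqref{short}, it shows that $\Sm$ attracts $\mathcal F_\Lambda$ at rate $\ld_Q$.

It remains to identify the limit. Choose $t_j\in[j-1,j]$ such that $V_{t_j}$ is integral and $\|H\|_{L^2(\mu_{t_j})}\to0$. Choose positive numbers $\ep_j\to0$ that bound both this norm and $\hgt(\mu_{t_j})$. By \eqref{rough},
\[
\int\tau^2\dd\mu_{t_j}\le-\int\ip H{\nabla\psi}\dd\mu_{t_j}+C\ep_j^2\le C\ep_j^2.
\]
Thus \eqref{standing} holds, if $C_0$ was chosen large. Lemma \ref{lem_count} and \eqref{jac} give integers $0\le k_j\le Q$ such that $\mu_{t_j}-k_j\vol_\Sm\to0$ weakly. The mass is monotone, so $k_j$ is eventually a constant $k$. For $t\in[j,j+1]$ and smooth $\zeta\ge0$, \eqref{brakke} and the finiteness of $\iint|H|^2$ give
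\[
\mu_{t_{j+2}}(\zeta)-o(1)\le\mu_t(\zeta)\le\mu_{t_j}(\zeta)+o(1).
\]
Hence $\mu_t\to k\vol_\Sm$. \qed

\subsection{Proof of Theorem A(ii)}

The idea is that a flow starting from an almost optimal section has only enough area to spend on decay at rate $\ld_Q$.

Write $\kappa=\ld_Q$ and fix $\eta>0$. Choose a Lipschitz $Q$-valued section with $\int\sum|u_a|^2=1$ and $E(u)\le\kappa+\eta$. Let $\mu_t$ be an enhanced flow starting from the graph of $\ep u$. For small $\ep$ it belongs to $\mathcal F_\Lambda$, and $I(0)=\ep^2+O(\ep^3)$. In this proof the symbols $O$ and $o$ refer to $\ep\to0$ and may depend on $u$, but $C$ does not depend on $u$ or $\eta$.

By hypothesis, $\hgt(\mu_t)=O(\ep e^{-\ld t})$. Lemma \ref{lem_mean} gives $\hgt(\mu_1)\le C\ep$. Applying the hypothesis from time $1$ on, and \eqref{short} before that time, we obtain
\begin{equation}\label{c0}
I(t)\le C\ep^2e^{-2\ld t}\qquad\text{for all }t\ge0.
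\end{equation}
By \eqref{degree}, the limit of the mass is at least $Q|\Sm|$. So \eqref{area} gives
\begin{equation}\label{c1}
\int_0^\infty\!\!\int|H|^2\dd\mu_t\dd t\le\mu_0(M)-\lim_{t\to\infty}\mu_t(M)\le\tfrac12(\kappa+\eta)\ep^2+O(\ep^3).
\end{equation}
As $\eta$ is arbitrary, this shows that $\kappa\ge0$.

Put $A(t)=-\int\ip H{\nabla\psi}\dd\mu_t=\int\tr_L\Hess\psi\dd V_t$. It is integrable on $[0,\infty)$ by \eqref{c0} and \eqref{c1}. Apply \eqref{brakke2} to $\psi$. Apply it also to a non-negative function that equals $a-\psi$ near all the supports, where $a=O(\ep^2)$ is a constant. Since the total drop of the mass is $O(\ep^2)$, the two inequalities give
\begin{equation}\label{c2}
I(t)=I(0)-\int_0^tA+O(\ep^4)
\end{equation}
uniformly in $t$. In particular, $\int_0^\infty A=\ep^2+o(\ep^2)$. Integrating \eqref{poincare} in time, with the height bound $O(\ep e^{-\ld t})$, gives $2\kappa\int_0^\infty I\le\ep^2+o(\ep^2)$. On $U$ we have $|\nabla\psi|^2=4\psi$. Therefore
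\[
\int_0^\infty\!\!\int\big|H+\tfrac\kappa2\nabla\psi\big|^2
=\int_0^\infty\!\!\int|H|^2-\kappa\int_0^\infty A+\kappa^2\int_0^\infty I\le\tfrac12\eta\ep^2+o(\ep^2).
\]
Now $A-2\kappa I=-\int\ip{H+\frac\kappa2\nabla\psi}{\nabla\psi}\dd\mu_t$. By \eqref{c0} and the Cauchy--Schwarz inequality, $\int_0^\infty|A-2\kappa I|\le C\sqrt\eta\,\ep^2$ for small $\ep$. Then \eqref{c2} gives
\[
I(t)+2\kappa\int_0^tI=\ep^2+r(t),\qquad|r(t)|\le C\sqrt\eta\,\ep^2.
\]
The solution of this integral equation is
\[
I(t)=\ep^2e^{-2\kappa t}+r(t)-2\kappa\int_0^te^{-2\kappa(t-s)}r(s)\dd s\ge\ep^2\big(e^{-2\kappa t}-C\sqrt\eta\big).
\]
Compare with \eqref{c0} and let $\eta\to0$. We get $e^{-2\kappa t}\le Ce^{-2\ld t}$ for all $t$, and so $\ld\le\kappa$. \qed

\subsection{Proof of Theorem B}

We use two regularity theorems. The first is Brakke's \cite{Brakke,KT,Tonegawa}, in the form used in \cite[\S2]{LS}. If integral Brakke flows converge as measures, at each time of an interval, to the static flow $\vol_\Sm$, then on any compact interior subinterval they are eventually smooth and converge smoothly. The second is White's \cite{White05}. There is $\eta_0>0$ such that a smooth compact flow on $[0,T)$ extends smoothly past $T$ if its Gaussian density is less than $1+\eta_0$ at every point of $M\times(0,T]$.

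(ii) We may assume that $\Lambda>|\Sm|$. By Theorem A(i), $\mu_t\to k\vol_\Sm$ with $k\in\{0,1\}$. If $k=0$, Lemma \ref{lem_mean} with $f=1$ shows that the flow vanishes in finite time. For an enhanced flow of degree one, this case is excluded by \eqref{degree}.

If $k=1$, apply Brakke's theorem to the time translates of the flow. For large $t$ the flow is the graph of a section $u(t)$, and $u(t)\to0$ smoothly. Both $u$ and the zero section solve the graphical flow equation. So $u$ solves a homogeneous linear parabolic system whose coefficients converge smoothly to those of the linearized flow. By interior estimates and \eqref{decay},
\[
\|u(t)\|_{C^j}\le C_j\sup_{\Sm\times[t-1,t]}|u|=O(e^{-\ld_1t}).
\]

(iii) By Theorem A(i) with $Q=2$, the flow stays in $U$ and converges to $k\vol_\Sm$, with $k\le2$. The times $t_j$ in \S\ref{sec_A1} can be chosen so that $V_{t_j}$ and $T_{t_j}$ agree modulo two. Since $T_{t_j}$ has degree one, the counting function $f$ of $V_{t_j}$ is odd almost everywhere. By Lemma \ref{lem_count}, $k$ is odd. Thus $k=1$, and (ii) applies from a large time on.

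(i) Let the initial section have $C^1$ norm at most $\delta$, and suppose that its smooth flow $\Gamma_t$ has a finite maximal time $T$. By Theorem A(i), the height is at most $C\delta$ on $[0,T)$. The volume is at most $|\Sm|+C\delta$. The projection $\Gamma_t\to\Sm$ is homotopic to a diffeomorphism, so it is onto, and $\pi_\#\mu_t\ge(1-C\delta)\vol_\Sm$. These three facts give
\begin{equation}\label{weakclose}
|\mu_t(\zeta)-\vol_\Sm(\zeta)|\le C\delta\|\zeta\|_{C^1}\qquad\text{for }t<T.
\end{equation}

Let $\rho$ be the kernel in \eqref{mono}. There is $r>0$ such that, for $0<t_0-t\le r^2$ and any $z_0$, the integral of $e^{Cr^2}\rho(\cdot,t)$ is less than $1+\eta_0/2$ over $\Sm$ and over every graph of sufficiently small $C^1$ norm. Indeed, these submanifolds are uniformly close to planes in $C^1$ at small scales.

Let $t_0\le T$. If $t_0\le r^2$, use \eqref{mono} from time $0$. If $t_0>r^2$, use it from time $t_0-r^2$, together with \eqref{weakclose}. In both cases the Gaussian density at $(z_0,t_0)$ is less than $1+\eta_0$, provided that $\delta$ is small in terms of $r$. By White's theorem the flow extends past $T$, a contradiction. So the flow is smooth for all time, and (ii) gives its convergence. \qed

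\medskip

If $\Sm$ is oriented and $\ld_*>0$, then $\ld_Q\ge\ld_*$ for all $Q$, by Theorems C and A(ii). Moreover, a flow that starts in a fixed tube eventually enters every thinner one. In this case the tubes in Theorem B(ii) and (iii) can be chosen independently of $\Lambda$. In view of Proposition A(i), this contains the convergence theorem of \cite{LS}.

\subsection{Local uniqueness}

\begin{cor}\label{cor_unique}
\begin{enumerate}
\item Suppose that $\ld_Q>0$ and $\Lambda<(Q+1)|\Sm|$. A stationary integral $n$-varifold of mass at most $\Lambda$, for which $\int d^2$ is sufficiently small, is an integer multiple of $\Sm$.
\item If $\ld_Q>0$ and $\Sm$ is oriented, then $Q[\![\Sm]\!]$ is the unique mass minimizer among the integral cycles of degree $Q$ in some tube.
\item If $\ld_*>0$, there is a tube in which every compactly supported stationary $n$-varifold is supported in $\Sm$.
\end{enumerate}
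\end{cor}

\begin{proof}
For (i) and (iii), apply Theorems A and C to the static flow. For (ii), let $T_0$ have degree $Q$ and mass at most $Q|\Sm|$, and take an enhanced flow from it. By Theorem A(i) and \eqref{degree}, $\mu_t\to Q\vol_\Sm$. So the mass is constant and $H=0$. By \eqref{brakke}, the measures $\mu_t$ are non-increasing, and hence constant. Thus $T_0$ is supported in $\Sm$, and $T_0=\pi_\#T_0=Q[\![\Sm]\!]$.
\end{proof}

For $Q=1$, part (ii) is a theorem of White \cite{White94}.

\appendix

\section{Examples related to the stability conditions}\label{apx}

Let $N\to\Sm$ be a Euclidean vector bundle with a metric connection, and let $c\ge0$. Near the zero section consider the metric
\[
g=\big(1-\tfrac cn|y|^2\big)\,\pi^*g_\Sm+|\nabla y|^2,
\]
and extend it to a closed manifold. The zero section is fixed by the isometry $y\mapsto-y$, so it is totally geodesic. Its normal connection is the given one, and the expansion of the area element shows that $B=-c$.

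\subsection{Closed geodesics with $\ld_Q>0>\ld_{Q+1}$}

Let $\Sm$ be a circle, and let $N$ be the flat complex line bundle with holonomy $e^{2\pi\sqrt{-1}/(Q+1)}$. A Lipschitz multivalued map on an interval has Lipschitz branches \cite[Proposition 1.2]{DS11}. So a $Q$-valued section splits into sections over covers of degree at most $Q$. The holonomy on these covers is nontrivial, and hence $\ld_Q>0$ for small $c$. The cover of degree $Q+1$ has parallel sections, so $\ld_{Q+1}=-c$.

For $c=0$, the graphs of these parallel sections are closed geodesics of length $(Q+1)|\Sm|$, arbitrarily close to $\Sm$. Thus Theorem A(i) and Corollary \ref{cor_unique}(i) fail for $\Lambda=(Q+1)|\Sm|$. For $c>0$ the graphs are shorter than $(Q+1)|\Sm|$, and they move away from $\Sm$ according to $\dot y=cy/(1-c|y|^2)$. So the constant $\ep$ in Theorem A(i) must depend on $\Lambda$.

\subsection{A sphere with $\ld_1>0>\ld_2$}

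On the trivial complex line bundle over the round $S^2$, take the connection $\mathrm d+\frac{\sqrt{-1}}2\chi\,\mathrm d\vartheta$. Here $\vartheta$ is the longitude, and $\chi$ vanishes near the poles and equals one outside the polar caps of radius $r$. The holonomy is $-1$ along each latitude of a fixed equatorial band. So $\int|\nabla s|^2$ controls $\int|s|^2$ over this band. By the Kato and Poincar\'e inequalities, $\int|\nabla s|^2\ge2c\int_{S^2}|s|^2$ for some $c>0$ independent of $r$. With this $c$ we have $\ld_1\ge c$.

Now consider the two-valued section $\pm\zeta e^{-\sqrt{-1}\vartheta/2}$, where $\zeta$ is a logarithmic cutoff that vanishes on the caps. Its Dirichlet energy is $2\int|\nabla\zeta|^2$, which tends to zero with $r$, while $\zeta\to1$ almost everywhere. Hence $\ld_2<0$ for small $r$.

\subsection{A surface with $\inf_Q\ld_Q>0\ge\ld_*$}

Let $\Sm$ be a hyperbolic surface of genus two. Let $N$ be a line bundle of degree $-1$, with constant curvature $K=-\frac12$, and let $c=\frac38$. By \eqref{BK}, $\int\sum|\nabla u_a|^2\ge\frac12\int\sum|u_a|^2$. So $\ld_Q\ge\frac18$ for all $Q$.

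On the upper half plane $\{x_2>0\}$, the pulled-back connection is gauge equivalent to $\mathrm d+\sqrt{-1}A$, with $A=\pm\mathrm dx_1/(2x_2)$. This form is coclosed and has length $\frac12$. The unit section $s=1$ therefore satisfies $\nabla^*\nabla s=\frac14s$, and $e^{t/8}s$ solves the linearized flow $\pl_ts=-\nabla^*\nabla s+cs$.

Since $\pi_1(\Sm)$ is residually finite, there are finite covers $\Sm_j$ with injectivity radius tending to infinity. Cutting off $s$ outside larger and larger balls gives sections $s_j$ over $\Sm_j$, with $\max|s_j|=1$. Their linearized flows are bounded by $e^{ct}$, by the maximum principle. They converge locally to $e^{t/8}s$, because bounded solutions on the hyperbolic plane are unique.

Given $T$, take $j$ large and then $\ep$ small. By smooth dependence on the initial data, the mean curvature flow of the immersed graph of $\ep s_j$ is smooth on $[0,T]$, and
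\[
\hgt(\mu_T)\ge\tfrac12e^{T/8}\hgt(\mu_0).
\]
Thus $\Sm$ attracts each class $\mathcal F_\Lambda$ at rate $\frac18$, but does not attract the class of all smooth immersed flows at any rate. By Theorem C, $\ld_*\le0$.

\end{document}
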